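\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{oq}{Open Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cK}{\mathcal{K}}

\title{A Rank-Dependent Superlogarithmic Lower Bound\\
for Distributed Maximal Matching on Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how the complexity of hypergraph maximal matching in the \LOCAL{} model depends on the rank $r$ and the number of nodes $n$. Balliu, Brandt, Kuhn, and Olivetti proved lower bounds of $\Omega(\min\{\Delta r,\log_{\Delta r}n\})$ deterministic and $\Omega(\min\{\Delta r,\log_{\Delta r}\log n\})$ randomized rounds, where $\Delta$ is the maximum degree. These bounds, and the recent randomized bounds of Khoury and Schild, are $O(\log n/\log\log n)$ for every rank.

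We prove a lower bound in which $\log n$ is multiplied by $\log r$. If $\log r\ge C(\log\log n)^2$, then every deterministic or randomized algorithm needs
\[
 \Omega\left(\frac{\log n\cdot\min\{\log r,\sqrt{\log n}\}}{(\log\log n)^3}\right)
\]
rounds, even if every node has fewer than $r$ neighbors. The complexity is therefore superlogarithmic already for rank $2^{\operatorname{poly}(\log\log n)}$, and it is $\log^{1+\Omega(1)}n$ for rank $2^{(\log n)^{\varepsilon}}$. The hard instances are built on a sparse random graph in a high-dimensional torus. We show that a fast algorithm would give a self-map of the torus whose derivative is too small for its topological degree.
\end{abstract}

\section{Introduction and Related Work}

In the \LOCAL{} model \cite{Lin92}, the nodes of a network exchange messages of unlimited size in synchronous rounds, and the cost of an algorithm is its number of rounds. Maximal matching (MM) and maximal independent set (MIS) are basic problems in this model. On $n$-node graphs, both can be solved in $O(\log n)$ randomized rounds \cite{ABI86,Lub86}, and both need $\Omega(\log n/\log\log n)$ deterministic rounds \cite{BBH19}. For MM, a deterministic algorithm with $O(\log n\,(\log\log n)^2)$ rounds was found very recently \cite{BLS26}.

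\paragraph{Maximal Matching in Hypergraphs.}
A hypergraph consists of $n$ nodes and a family of node sets, called hyperedges. Its rank $r$ is the size of a largest hyperedge, and its maximum degree $\Delta$ is the largest number of hyperedges through one node. Two nodes are neighbors, and can communicate, if some hyperedge contains both. A matching is a set of pairwise disjoint hyperedges, and it is maximal if no hyperedge can be added to it. Hypergraph MM is a standard subroutine, for example for edge coloring and for approximating maximum matchings in graphs \cite{FGK17,Har20}.

\paragraph{Known Upper Bounds.}
Running the greedy algorithm along a coloring takes $O(\Delta r+\log^*n)$ rounds. Luby's algorithm on the line graph takes $O(\log(\Delta n))$ rounds, which is $O(r\log n)$ for all $\Delta$. Harris \cite{Har20} gave a deterministic algorithm with $\tilde O((r^2\log\Delta+r\log^2\Delta)\log n)$ rounds. Network decomposition gives bounds that are independent of $\Delta$ and $r$, namely $O(\log^2n)$ randomized \cite{LS93} and $\tilde O(\log^2n)$ deterministic rounds \cite{GG24}. Here $\tilde O(x)$ and $\tilde\Omega(x)$ hide factors polylogarithmic in $x$.

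\paragraph{Known Lower Bounds.}
Our starting point is the main theorem of Balliu, Brandt, Kuhn, and Olivetti \cite{BBKO23}. Using round elimination on linear hypertrees, they showed that hypergraph MM needs $\Omega(\min\{\Delta r,\log_{\Delta r}n\})$ deterministic and $\Omega(\min\{\Delta r,\log_{\Delta r}\log n\})$ randomized rounds. The best choice of $\Delta$ and $r$ gives $\Omega(\log n/\log\log n)$ and $\Omega(\log\log n/\log\log\log n)$, respectively.

Stronger randomized bounds follow from work on graphs. Improving on \cite{KMW16}, Khoury and Schild showed that MM needs $\Omega(\sqrt{\log n})$ rounds already for $r=2$ \cite{KS25}. They later proved a randomized bound of $\Omega(\log n/\log\log n)$ for MIS \cite{KS26}. By exchanging the roles of nodes and edges, this becomes a bound for MM in hypergraphs of rank $n^{\Omega(1)}$. All these results are compatible with an algorithm that takes $O(\log n)$ rounds for every rank.

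\subsection{Our Contributions}

For constant rank, $O(\log n)$ rounds suffice. For growing rank and unrestricted degree, the algorithms above pay an additional factor of $\min\{r,\log n\}$. We ask whether such a factor is necessary.

\begin{quote}
\textbf{Question 1.} Can hypergraph MM be solved in $\tilde O(\log n)$ rounds, at least when the rank is much smaller than $n$?
\end{quote}

\paragraph{Maximal Matching Lower Bound.}
The answer is no. Over a wide range of ranks, every algorithm pays a factor of nearly $\log r$.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that the following holds for all sufficiently large $n$ and all $r$ with $\log r\ge C(\log\log n)^2$. Every deterministic or randomized \LOCAL{} algorithm that finds a maximal matching with probability at least $1/n$ in each $n$-node hypergraph of rank at most $r$ requires
\[
 \Omega\left(\frac{\log n\cdot\min\{\log r,\sqrt{\log n}\}}{(\log\log n)^3}\right)
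\]
rounds. This holds even with shared randomness, and even if every node has fewer than $r$ neighbors.
\end{theorem}

In the bounds of \cite{BBKO23}, the term that depends on $n$ is divided by $\log(\Delta r)$, because the instances are trees. In Theorem~\ref{thm:main} it grows with the rank. Two special cases are the following.

\begin{corollary}
Hypergraph MM requires $\omega(\log n)$ rounds whenever $\log r=\omega((\log\log n)^3)$. For each constant $0<\varepsilon\le1/2$, it requires $\tilde\Omega(\log^{1+\varepsilon}n)$ rounds for rank $r=2^{(\log n)^\varepsilon}$.
\end{corollary}

Hypergraph MM has constant locality in the sequential $\mathsf{SLOCAL}$ model of \cite{GKM17}. Hence the bound of Theorem~\ref{thm:main} also applies to every generic simulation of such algorithms on networks of maximum degree $r$.

\paragraph{Limits of the Result.}
We do not match the $O(\log^2n)$ upper bound, since our bound stops growing at $\log r\approx\sqrt{\log n}$. Also, $n$ counts nodes, as in \cite{BBKO23}, and our instances have superpolynomially many hyperedges. By Luby's algorithm, every superlogarithmic randomized lower bound needs such instances. In particular, Theorem~\ref{thm:main} cannot hold on linear hypertrees, and it does not replace the bound of \cite{BBKO23} for small $\Delta r$.

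\paragraph{Technical Remarks.}
The idea of giving each node of a skeleton graph a long list of candidates, with random conflicts along the edges, is due to Khoury and Schild \cite{KS26}. Their skeleton has high girth and their analysis uses round elimination. We use a different skeleton and a different analysis. Smoothing a map and bounding its Jacobian against its degree is a classical geometric technique, see for example \cite{BCG95}. Randomly sampled geometric graphs serve as hard instances in \cite{FS02}, and reverse hypercontractivity is applied to random walks in \cite{MOR06}. In our proof, a graph of degree $D$ forces topological complexity in about $\log^2D$ dimensions. A similar quadratic relation appears in the small triangulations of projective space in \cite{AAK22}, which we do not use.

\subsection{Road Map}

Section~\ref{sec:overview} explains the proof informally, and Section~\ref{sec:defs} fixes the model and lists the tools we cite. Section~\ref{sec:nested} constructs the skeleton graph and proves a geometric impossibility result for it. Section~\ref{sec:mm} derives Theorem~\ref{thm:main} from this result. Section~\ref{sec:open} contains open questions.

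\section{High-Level Overview of the Lower Bound}\label{sec:overview}

This section ignores factors of $\operatorname{poly}(\log\log n)$.

\paragraph{From Algorithms to Nested Sets.}
In a greedy algorithm, the later of two adjacent nodes must know the output of the earlier one. It then depends on every input on which the earlier one depends. Thus the dependency sets of adjacent nodes are nested. From a skeleton graph $G$ of degree $D$, we build hypergraphs of rank $D^{O(1)}$ on which every algorithm behaves in this way, up to a small error. It remains to find a graph of small degree in which nested sets must reach far.

\paragraph{The Skeleton.}
The nodes of $G$ form a fine grid in a torus of dimension $k\approx\log n$. Each node is joined to about $D$ nodes at random Gaussian offsets. An edge has length about $\sqrt k$, but there are too few paths for any of them to keep a fixed direction. A path with $t\ge k$ edges travels a Euclidean distance of only $R\approx t\sqrt{\log D}$.

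\paragraph{Centers.}
Map each node to the center of the smallest ball containing its dependency set. If one set contains another, then the squared distance between their centers is at most the difference of their squared radii. So the centers of a chain of sets can be covered by $\ell$ balls of radius $R/\sqrt\ell$, for every $\ell$.

Now smooth this map by a Gaussian of standard deviation $\sigma$. Where the sets under the Gaussian behave like a chain, the $i$-th singular value of the derivative is at most about $R/(\sigma i^{3/2})$. However, the map stays within bounded distance of the identity, so the sum of its principal $j\times j$ minors has average $\binom kj$. If the exceptional points have measure $k^{-\Omega(j)}$, these two facts force $R\gtrsim\sigma k\sqrt j$.

\paragraph{The Issue with Sparse Graphs.}
The sets are nested only along the few edges of $G$. A spectral argument shows that the inequality for the centers then holds, up to a constant factor, for all but a $D^{-\Omega(1)}$ fraction of Gaussian steps. On its own, this allows only $\sigma\approx1$ and $j\approx\log D$, which gives $t\approx k$.

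\paragraph{Amplification by Alternating Walks.}
The spectral bound can be iterated: a Gaussian walk violates the inequality in $m$ consecutive steps with probability $D^{-\Omega(m)}$. Near an exceptional point at scale $\sigma=\sqrt m$, there are two large sets all of whose pairs violate it. By a reverse H\"older inequality, the walk alternates between them with probability $k^{-O(m^2)}$. For $m\approx\log D$, comparing the two probabilities shows that the exceptional points have measure $k^{-\Omega(m^2)}$. We can thus take $\sigma\approx\sqrt{\log D}$ and $j\approx\log^2D$, which gives $t\approx k\log D$.

\section{Definitions and Notation}\label{sec:defs}

Logarithms are natural unless a base is given, $[q]=\{1,\dots,q\}$, and $|x|$ is the Euclidean norm. For a matrix $M$, we write $s_1(M)\ge s_2(M)\ge\dots$ for its singular values, $\|M\|=s_1(M)$, and $\|M\|_*=\sum_is_i(M)$. The entrywise product is denoted by $\circ$. The letter $g$ denotes a standard Gaussian vector in $\RR^k$.

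\subsection{The \LOCAL{} Model}

Nodes have unique identifiers and know $n$, $\Delta$, and $r$. They may use private and shared random bits. After $T$ rounds, each node reports which of its hyperedges are in the matching. We use only one property of the model: once the identifiers and all random bits are fixed, the output of a node $v$ is determined by the hyperedges that contain a node at distance at most $T$ from $v$. If port numbers are needed, we order the hyperedges at each node lexicographically by their identifiers.

\subsection{Tools}

We use two standard Gaussian estimates. First, $\Pr[|g|>\sqrt k+x]\le e^{-x^2/2}$ for $x\ge0$. Second, the expected maximum of $\ell$ centered Gaussian variables of variance at most $1$ is at most $\sqrt{2\log\ell}$.

We also use standard facts on singular values \cite[Chapter 3]{HJ91}. Weyl's inequality states that $s_{i+i'-1}(M+M')\le s_i(M)+s_{i'}(M')$. It implies that $\sum_{i>\ell}s_i(M)\le\|M-M'\|_*$ whenever $M'$ has rank at most $\ell$. If $0\le M\le M'$ entrywise, then $\|M\|\le\|M'\|$.

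\begin{theorem}[Matrix Bernstein inequality \cite{Tro12}]\label{thm:bernstein}
Let $Y_i$ be independent symmetric $N\times N$ random matrices with $\EE Y_i=0$, $\|Y_i\|\le1$, and $\|\sum_i\EE Y_i^2\|\le D$. Then for $x\ge0$ we have $\Pr[\|\sum_iY_i\|\ge x]\le2N\exp(-x^2/(2D+2x/3))$.
\end{theorem}

\begin{theorem}[Reverse H\"older inequality; special case of {\cite[Theorem 1]{CDP15}}]\label{thm:holder}
Let $Y_1,\dots,Y_\ell$ be jointly Gaussian vectors in $\RR^k$, each of them standard. Suppose that their joint covariance matrix is at least $pI$ in the semidefinite order, where $p>0$. Then for all measurable sets $A_1,\dots,A_\ell$,
\[
 \Pr[Y_i\in A_i\text{ for all }i]\ \ge\ \prod_{i=1}^{\ell}\Pr[Y_i\in A_i]^{1/p}.
\]
\end{theorem}

Finally, let $f\colon\RR^k\to\RR^k$ be smooth and $L\ZZ^k$-periodic. The self-map $z\mapsto z+f(z)$ of the torus $\TT=\RR^k/L\ZZ^k$ is homotopic to the identity, so it has degree $1$. Writing $\nabla f$ for the Jacobian matrix, we therefore have
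\begin{equation}\label{eq:degree}
 \EE_{z\in\TT}\det(I+\nabla f(z))=1.
\end{equation}

\section{Lower Bound for Nested Families}\label{sec:nested}

In this section and the next, $k$ is a sufficiently large integer, and $m$ is an integer with $\log k\le m\le\sqrt k$. We set
\[
 D=k^{2000m},\qquad L=k^3,\qquad R=\frac{10^{-6}\,k\,m^{3/2}}{\sqrt{\log k}},\qquad
 t=\left\lfloor\frac{10^{-9}\,k\,m}{\log k}\right\rfloor .
\]
Note that $k\le R\le k^{7/4}$, that $1\le t\le k^{3/2}$, and that $\log D=o(k)$.

\subsection{The Skeleton Graph}

Let $\Gamma=k^{-2}\ZZ^k$. For $x\in\RR^k$, let $\hat x\in\Gamma$ be the nearest grid point, with ties rounded up in each coordinate. Then $|x-\hat x|\le k^{-3/2}/2$. The points with the same $\hat x$ form a \emph{cell} of volume $k^{-2k}$. The node set is $V=\Gamma/L\ZZ^k$, and it has size $N=k^{5k}$. For $u,v\in V$, we write $v-u$ for a shortest vector representing their difference. Define
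\[
 P_{uv}=\begin{cases}\Pr[\hat g=v-u]&\text{if }0<|v-u|\le k,\\0&\text{otherwise.}\end{cases}
\]
The matrix $P$ is symmetric, its row sums are at most $1$, and its entries are at most $k^{-2k}\le1/D$.

\begin{lemma}\label{lem:graph}
There is a graph $G$ on $V$, with adjacency matrix $A_G$, such that:
\begin{enumerate}
 \item[(a)] every degree is at most $2D$, and every edge $\{u,v\}$ satisfies $|v-u|\le k$;
 \item[(b)] $\|A_G/D-P\|\le D^{-1/3}$;
 \item[(c)] any two nodes $u,v$ at distance at most $t$ in $G$ satisfy $|v-u|\le R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Include each pair $\{u,v\}$ independently with probability $DP_{uv}$. By a Chernoff bound, (a) fails with probability at most $Ne^{-D/3}=o(1)$. The matrix $A_G-DP$ is a sum of independent centered matrices, one per pair, that satisfy the hypotheses of Theorem~\ref{thm:bernstein}. With $x=D^{2/3}$, we see that (b) fails with probability at most $2N\exp(-D^{1/3}/3)=o(1)$.

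For (c), let $1\le\ell\le t$, and let $g_1,\dots,g_\ell$ be independent copies of $g$. The expected number of simple paths with $\ell$ edges whose endpoints satisfy $|v-u|>R$ is at most
\[
 ND^\ell\Pr\big[|\hat g_1+\dots+\hat g_\ell|>R\big]
 \le ND^t\Pr\big[\sqrt t\,|g|>R-1\big]\le ND^te^{-R^2/(8t)}.
\]
The first inequality holds because the rounding errors add up to at most $1$. The second holds because $R^2/t\ge10^{-3}km^2$ is much larger than $k$. We have $\log(D^t)\le2\cdot10^{-6}km^2$ and $\log(Nt)=o(km^2)$. So the sum over all $\ell\le t$ is $o(1)$.
\end{proof}

We fix such a graph $G$. The next definition is a fractional version of nested dependency sets.

\begin{definition}\label{def:nested}
A \emph{nested family} consists of functions $f_v\colon V\to[0,1]$, one for each $v\in V$, such that:
\begin{enumerate}
 \item[(N1)] $f_v(v)=1$;
 \item[(N2)] $f_v(y)=0$ whenever $|y-v|>R$;
 \item[(N3)] for each edge $\{u,v\}$ of $G$, we have $f_u\le f_v+k^{-4}$ everywhere or $f_v\le f_u+k^{-4}$ everywhere.
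\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:nested}
There is no nested family.
\end{theorem}

For example, orient the edges of $G$ arbitrarily, and let $f_v$ be the indicator of the nodes reachable from $v$. Then (N1) and (N3) hold, so (N2) fails. By Lemma~\ref{lem:graph}(c), the endpoints of some directed path are at distance more than $t$ in $G$.

For the rest of the section, we assume for a contradiction that a nested family exists.

\subsection{Centers and Levels}

We lift everything to the grid. Two points $x,y\in\Gamma$ are \emph{adjacent} if $|x-y|\le k$ and their images in $V$ are adjacent. We write $f_x(y)$ for the value at these images.

\begin{lemma}\label{lem:centers}
Each $x\in\Gamma$ can be given a \emph{center} $c(x)\in\RR^k$ and an integer \emph{level} $a(x)\in[0,R^2]$ such that $c(x)-x$ and $a(x)$ are $L\ZZ^k$-periodic, $|c(x)-x|\le R$, and
\begin{equation}\label{eq:edge}
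 |c(x)-c(x')|^2\le|a(x)-a(x')|+2\qquad\text{for all adjacent }x,x'.
\end{equation}
\end{lemma}

\begin{proof}
For $x\in\Gamma$ and $p\in\RR^k$, let
\[
 \Phi_x(p)=\max_{y\in\Gamma,\ |y-x|\le R}\Big(|p-y|^2-9R^2\big(1-f_x(y)\big)\Big).
\]
The function $\Phi_x(p)-|p|^2$ is a maximum of affine functions and hence convex. So $\Phi_x$ has a unique minimizer $c(x)$, and its minimum value $\phi(x)$ satisfies
\begin{equation}\label{eq:strong}
 \Phi_x(p)\ge\phi(x)+|p-c(x)|^2\qquad\text{for all }p.
\end{equation}
Taking $y=x$ and using (N1), we get $\Phi_x(p)\ge|p-x|^2$. Therefore $|c(x)-x|^2\le\phi(x)\le\Phi_x(x)\le R^2$. Set $a(x)=\lfloor\phi(x)\rfloor$. Periodicity is clear.

Let $x,x'$ be adjacent. By (N3), we may assume $f_x\le f_{x'}+k^{-4}$. We claim that $\Phi_x(c(x'))\le\phi(x')+1$. Consider the term of a point $y$ in $\Phi_x(c(x'))$, and note that $9R^2k^{-4}\le1$.
\begin{itemize}
 \item If $|y-x'|\le R$, then the term exceeds the term of $y$ in $\Phi_{x'}(c(x'))$ by at most $1$.
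 \item Otherwise $R<|y-x'|\le R+k<L/2$. Then $f_{x'}(y)=0$ by (N2), and so $f_x(y)\le k^{-4}$. Since $|c(x')-y|\le2R+k\le3R$, the term is at most $1$.
\end{itemize}
This proves the claim. By \eqref{eq:strong}, we get $|c(x')-c(x)|^2\le\phi(x')-\phi(x)+1$, which implies \eqref{eq:edge}.
\end{proof}

Extend $c$ and $a$ to $\RR^k$ by $c(x)=c(\hat x)$ and $a(x)=a(\hat x)$. Then $|c(x)-x|\le R+1$ for all $x$, and there are at most $R^2+1\le k^4$ levels. We call a pair $x,y\in\RR^k$ \emph{violating} if
\[
 |c(x)-c(y)|^2>25\big(|a(x)-a(y)|+2\big).
\]
Let $\sigma=\sqrt m$ and $\delta=k^{-10}$, and let $\gamma_z$ be the distribution of $z+\sigma g$.

\begin{definition}
A point $z\in\RR^k$ is \emph{bad} if there are unions of cells $A,B$ with $\gamma_z(A)>\delta$ and $\gamma_z(B)>\delta$ such that every pair in $A\times B$ is violating. Otherwise $z$ is \emph{good}.
\end{definition}

The set of bad points is open and periodic, so we view it as a subset of $\TT$. The smoothed center map is
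\[
 F(z)=\EE\,c(z+\sigma g).
\]
It is smooth, and $F(z)-z$ is periodic. Differentiating the Gaussian density and using $\EE g=0$ gives
\begin{equation}\label{eq:derivative}
 \nabla F(z)=\frac1\sigma\,\EE\big[(c(z+\sigma g)-z)\,g^\top\big].
\end{equation}
Since $c(z+\sigma g)-z$ is within distance $R+1$ of $\sigma g$, we have $\|\nabla F(z)\|\le1+(R+1)/\sigma\le k^2$ for all $z$.

\subsection{Proving the Lower Bound}

The contradiction comes from the following two lemmas, which are proved in Sections~\ref{sec:bad} and~\ref{sec:good}.

\begin{lemma}\label{lem:bad}
A uniformly random point of $\TT$ is bad with probability at most $k^{-90m^2}$.
\end{lemma}

\begin{lemma}\label{lem:good}
If $z$ is good, then $\nabla F(z)=M+M'$, where $s_i(M)\le km\,i^{-3/2}/2000$ for all $i\in[k]$, and $\|M'\|_*\le k/100$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:nested}]
Let $j=m^2\le k$. For a $k\times k$ matrix $J$, let $E_j(J)$ be the sum of its principal $j\times j$ minors. This is the coefficient of $\zeta^j$ in $\det(I+\zeta J)$. For $\zeta>0$, apply \eqref{eq:degree} to $f(z)=\frac{\zeta}{1+\zeta}(F(z)-z)$. We obtain $\EE_z\det(I+\zeta\nabla F(z))=(1+\zeta)^k$, and comparing coefficients gives
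\begin{equation}\label{eq:minors}
 \EE_{z\in\TT}\,E_j(\nabla F(z))=\binom kj .
\end{equation}
Every $j\times j$ minor of $\nabla F(z)$ has absolute value at most $k^{2j}$. By Lemma~\ref{lem:bad}, the bad points contribute at most $k^{-88j}\binom kj\le\frac14\binom kj$ to the left side of \eqref{eq:minors}.

Now let $z$ be good, and write $J=\nabla F(z)=M+M'$ as in Lemma~\ref{lem:good}. Set $\tau=10j/k$. For complex $\zeta$ with $|\zeta|=\tau$, Weyl's inequality gives $|\det(I+\zeta J)|\le\prod_i(1+\tau s_i(J))$. By Cauchy's estimate,
\[
 |E_j(J)|\le\tau^{-j}\prod_i\big(1+\tau s_i(J)\big).
\]
Weyl's inequality also gives $s_{2i}(J)\le s_{2i-1}(J)\le s_i(M)+s_i(M')$. Hence
\[
 \sum_i\log\big(1+\tau s_i(J)\big)
 \le2\sum_{i\ge1}\log\Big(1+\frac{m^3}{200\,i^{3/2}}\Big)+2\tau\|M'\|_*
 \le8\Big(\frac{m^3}{200}\Big)^{2/3}+\frac j5\le\frac j2,
\]
where we used $\int_0^\infty\log(1+x^{-3/2})\,dx=2\pi/\sqrt3<4$. It follows that
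\[
 |E_j(J)|\le\Big(\frac kj\Big)^j\Big(\frac{\sqrt e}{10}\Big)^j\le\frac14\binom kj .
\]
So the left side of \eqref{eq:minors} is at most $\frac12\binom kj$, a contradiction.
\end{proof}

\subsection{Bad Points Are Rare}\label{sec:bad}

Whether a pair is violating does not change when both points are shifted by the same vector of $L\ZZ^k$. We can therefore define an operator on $L^2(\TT)$ by
\[
 (\cK f)(x)=\EE\big[\one[(x,x+g)\text{ is violating}]\cdot f(x+g)\big].
\]
We first transfer \eqref{eq:edge} from the edges of $G$ to Gaussian steps.

\begin{lemma}\label{lem:operator}
We have $\|\cK\|\le D^{-1/8}$.
\end{lemma}

\begin{proof}
For $u,v\in V$, set $Z_{uv}=1$ if they have lifts $x,y\in\Gamma$ with $|x-y|\le k$ that form a violating pair, and $Z_{uv}=0$ otherwise.

\emph{Step 1: one pair of levels.} Fix levels $a,a'$, and let $\rho^2=|a-a'|+2$. In this step, all matrices are restricted to the rows of level $a$ and the columns of level $a'$. Since $\pi^2\rho^2/L^2\le1/20$, there is a positive integer $\nu$ such that $\alpha=\nu\pi^2/L^2$ satisfies $1/20\le\alpha\rho^2\le1/10$. Define the periodic function
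\[
 \psi(\xi)=\prod_{i=1}^k\cos^{2\nu}(\pi\xi_i/L).
\]
For $|x|\le1$ we have $e^{-2x^2}\le\cos^2x\le e^{-x^2}$. Hence
\[
 e^{-2\alpha|\xi|^2}\le\psi(\xi)\le e^{-\alpha|\xi|^2}\qquad\text{whenever }|\xi|\le3R.
\]
Let $W_{uv}=2-2\psi(c(x)-c(y))\ge0$, where $x,y$ are any lifts of $u,v$. Lifts with $|x-y|\le k$ satisfy $|c(x)-c(y)|\le3R$. So \eqref{eq:edge} gives $W_{uv}\le4\alpha\rho^2\le2/5$ on the edges of $G$, while $Z_{uv}=1$ implies $W_{uv}\ge2-2e^{-25/20}\ge1$.

The function $\cos^2(\pi\xi_i/L)$ is a convex combination of characters of $\TT$, and hence so is $\psi$. Entrywise multiplication by $\chi(c(x)-c(y))$, for a character $\chi$, only multiplies rows and columns by numbers of modulus $1$. It thus preserves the operator norm. Consequently, entrywise multiplication by $W$ increases the norm of a matrix by a factor of at most $4$.

Let $\kappa=\lfloor(\log D)/7\rfloor$, and let $W^{\circ\kappa}$ be the entrywise power. By Lemma~\ref{lem:graph}(a) and (b),
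\begin{align*}
 \|P\circ Z\|\le\|P\circ W^{\circ\kappa}\|
 &\le\|(A_G/D)\circ W^{\circ\kappa}\|+\|(P-A_G/D)\circ W^{\circ\kappa}\|\\
 &\le2\,(2/5)^\kappa+4^\kappa D^{-1/3}\le6D^{-0.13}.
\end{align*}

\emph{Step 2: the whole operator.} Summing over at most $k^8$ pairs of levels, the unrestricted matrices satisfy $\|P\circ Z\|\le6k^8D^{-0.13}$. Split $\cK=\cK_0+\cK_1$, where $\cK_0$ contains the steps from $x$ to $y=x+g$ with $|\hat y-\hat x|\le k$. Then $\|\cK_1\|\le\Pr[|g|>k-1]\le e^{-k^2/4}$.

Consider a violating pair $x,y$ with $|\hat y-\hat x|\le k$, and let $u\ne v$ be the images of $\hat x,\hat y$ in $V$. Every point in the cell of $\hat y-\hat x$ is within distance $2k^{-3/2}$ of $y-x$. So the Gaussian density on this cell is at least half of the density at $y-x$. In other words, the density at $y-x$ is at most $2k^{2k}P_{uv}$. Writing $\int_u$ for the integral over the cell of $u$, we get
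\[
 |\langle f,\cK_0f'\rangle|\le2\sum_{u,v}(P\circ Z)_{uv}\Big(k^k\!\int_u|f|\Big)\Big(k^k\!\int_v|f'|\Big)
 \le2\,\|P\circ Z\|\,\|f\|_2\|f'\|_2,
\]
where the last step uses the Cauchy--Schwarz inequality on each cell. Altogether, $\|\cK\|\le12k^8D^{-0.13}+e^{-k^2/4}\le D^{-1/8}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bad}]
Let $z$ be uniform in $[0,L)^k$, and let $g_1,\dots,g_{3m}$ be independent copies of $g$. Define
\[
 x_i=z+\frac1{\sqrt2}\sum_{\ell=i}^{i+2m-1}g_\ell\qquad\text{for }i=1,\dots,m+1.
\]
Let $\mathcal V$ be the event that $(x_i,x_{i+1})$ is violating for all $i\in[m]$. We bound $\Pr[\mathcal V]$ from both sides.

The increments $x_{i+1}-x_i=(g_{i+2m}-g_i)/\sqrt2$ are independent standard Gaussian vectors. The image of $x_1$ in $\TT$ is uniform and independent of them. Hence, by Lemma~\ref{lem:operator},
\[
 \Pr[\mathcal V]=\EE_{x\in\TT}(\cK^m\one)(x)\le\|\cK\|^m\le D^{-m/8}=k^{-250m^2}.
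\]

Now condition on $z$. Each $Y_i=(x_i-z)/\sigma$ is a standard Gaussian vector. Let $\theta_1,\dots,\theta_{m+1}\in\RR^k$, and let $\Theta_\ell=\theta_1+\dots+\theta_\ell$, with $\Theta_0=0$. For $\ell\le m+1$, the coefficient of $g_\ell$ in $\sum_i\langle\theta_i,Y_i\rangle$ is $\Theta_\ell/\sqrt{2m}$. Since $\theta_\ell=\Theta_\ell-\Theta_{\ell-1}$, we have
\[
 \operatorname{Var}\sum_i\langle\theta_i,Y_i\rangle\ge\frac1{2m}\sum_{\ell=1}^{m+1}|\Theta_\ell|^2\ge\frac1{8m}\sum_{\ell=1}^{m+1}|\theta_\ell|^2 .
\]
So Theorem~\ref{thm:holder} applies with $p=1/(8m)$. Suppose that $z$ is bad, as witnessed by $A$ and $B$. Then $\mathcal V$ occurs if $x_i\in A$ for all odd $i$ and $x_i\in B$ for all even $i$. Thus
\[
 \Pr[\mathcal V\mid z]\ge\delta^{8m(m+1)}\ge k^{-160m^2}.
\]
The two bounds give $\Pr[z\text{ is bad}]\le k^{-90m^2}$.
\end{proof}

\subsection{The Derivative at a Good Point}\label{sec:good}

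\begin{proof}[Proof of Lemma~\ref{lem:good}]
Fix a good point $z$. All measures below refer to $\gamma_z$.

\emph{Step 1: each level has essentially one center.} Let $S_a$ be the set of points of level $a$, and let $i\in[k]$. We claim that the coordinate $c_i(x)$ lies in one interval of length $9$ for all $x\in S_a$ outside a set of measure at most $2\delta$. This is trivial if $\gamma_z(S_a)\le\delta$. Otherwise let
\[
 b=\inf\big\{b':\gamma_z(\{x\in S_a:c_i(x)\le b'\})>\delta\big\}.
\]
The part of $S_a$ with $c_i<b$ has measure at most $\delta$, and the part with $c_i\le b+1$ has measure more than $\delta$. Since $8^2>50$, every point of the latter part forms a violating pair with every point of $S_a$ with $c_i>b+9$. As $z$ is good, the points of $S_a$ with $c_i>b+9$ have measure at most $\delta$. This proves the claim.

Applying the claim to all coordinates gives a union of cells $S_a^*\subseteq S_a$ such that $\gamma_z(S_a\setminus S_a^*)\le2k\delta$ and $c(S_a^*)$ has diameter at most $9\sqrt k$. Call the level $a$ \emph{heavy} if $\gamma_z(S_a^*)>\delta$. Since $\Pr[|g|>2\sqrt k]\le e^{-k/2}<\delta$, each heavy level has a point $x_a\in S_a^*$ with $|x_a-z|\le2\sigma\sqrt k$. Let $p_a=c(x_a)$, and note that $|p_a-z|\le2R$. For heavy levels $a,a'$, some pair in $S_a^*\times S_{a'}^*$ is not violating, and so
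\begin{equation}\label{eq:curve}
 |p_a-p_{a'}|\le5\sqrt{|a-a'|+2}+18\sqrt k .
\end{equation}
Define
\[
 \mu_a=\EE\big[g\cdot\one[z+\sigma g\in S_a^*]\big],\qquad
 M=\frac1\sigma\sum_{a\text{ heavy}}(p_a-z)\,\mu_a^\top,\qquad M'=\nabla F(z)-M .
\]

\emph{Step 2: the matrix $M'$.} By \eqref{eq:derivative}, we have $M'=\sigma^{-1}\EE[e(z+\sigma g)\,g^\top]$, where $e(x)=c(x)-p_a$ if $x\in S_a^*$ for a heavy level $a$, and $e(x)=c(x)-z$ otherwise. In the first case, $|e|\le9\sqrt k$. The second case has probability at most $k^4(2k+1)\delta\le k^{-4}$, and there $|e|\le R+1+\sigma|g|$. Moreover, $\EE[(R+1+\sigma|g|)^2|g|^2]\le k^5$. By the Cauchy--Schwarz inequality,
\[
 \|M'\|_*\le\frac1\sigma\,\EE\big[|e|\,|g|\big]\le\frac{9k+\sqrt k}{\sigma}\le\frac k{100},
\]
since $\sigma\ge\sqrt{\log k}$ is large.

\emph{Step 3: the matrix $M$.} Let $\theta_a$ be a unit vector with $\langle\theta_a,\mu_a\rangle=|\mu_a|$. The sets $S_a^*$ are disjoint, so
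\[
 \sum_a|\mu_a|\le\EE\max\Big\{0,\max_a\langle\theta_a,g\rangle\Big\}\le\sqrt{2\log(k^4+1)}\le3\sqrt{\log k}.
\]
Set $\lambda=78R\sqrt{\log k}/\sigma=78\cdot10^{-6}km$. From $|p_a-z|\le2R$ we get $s_1(M)\le\lambda$.

Let $1\le\ell\le k/2$, and split $[0,R^2]$ into $\ell$ intervals of length $R^2/\ell\ge k$. By \eqref{eq:curve}, heavy levels in the same interval satisfy $|p_a-p_{a'}|\le26R/\sqrt\ell$. In the definition of $M$, replace all $p_a$ from the same interval by one of them. The resulting matrix $M_\ell$ has rank at most $\ell$, and
\[
 \ell\cdot s_{2\ell}(M)\le\sum_{i>\ell}s_i(M)\le\|M-M_\ell\|_*\le\frac{26R}{\sigma\sqrt\ell}\sum_a|\mu_a|\le\frac\lambda{\sqrt\ell}.
\]
For $i\ge2$, take $\ell=\lfloor i/2\rfloor\ge i/3$. We conclude that $s_i(M)\le6\lambda\,i^{-3/2}\le km\,i^{-3/2}/2000$ for all $i\in[k]$.
\end{proof}

\section{Lower Bound for Hypergraph MM}\label{sec:mm}

We now build hypergraphs on top of $G$ such that any algorithm with at most $t$ rounds would produce a nested family.

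\subsection{The Hypergraph Family}

We use the parameters
\[
 d=2D,\quad K=40d,\quad w=16K,\quad\beta=8k^6,\quad h=\beta w,\quad Q=2^{k^6},\quad q=\lceil e^{3\beta d}\rceil .
\]

\paragraph{The Nodes.}
The node set consists of $V$ and a set $U_e=\{e\}\times[h]\times[w]$ for each edge $e$ of $G$.

\paragraph{The Candidates.}
Each $v\in V$ has $Qq$ \emph{candidates}, indexed by $[Q]\times[q]$. Each candidate of $v$ has a word $\omega_e\in[w]^h$ for every edge $e$ at $v$. Its hyperedge is
\[
 \{v\}\cup\{(e,\ell,\omega_e(\ell)):e\ni v,\ \ell\in[h]\}.
\]
Two candidates are \emph{compatible} if their hyperedges are disjoint. For an edge $e=\{u,v\}$, candidates of $u$ and $v$ are compatible exactly when their words for $e$ differ in every position. Let $\mathcal B_e$ be the bipartite graph of these compatible pairs. Candidates of distinct nonadjacent nodes are always compatible.

\begin{lemma}\label{lem:gadget}
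The words can be chosen so that the following hold.
\begin{enumerate}
 \item[(i)] For each $v\in V$, each $x\in[Q]$, and each choice of one candidate per neighbor of $v$ in $G$, some candidate $(x,i)$ of $v$ is compatible with all chosen candidates.
 \item[(ii)] For each edge $e$ of $G$ and each set of at most $Q^2$ edges of $\mathcal B_e$, one can assign every edge of the set to one of its endpoints, its \emph{owner}, such that each candidate owns at most $K$ edges.
\end{enumerate}
\end{lemma}

We prove the lemma in Section~\ref{sec:gadget}, and fix such words.

\paragraph{The Instances.}
For an \emph{input} $X\in[Q]^V$, let $H_X$ be the hypergraph formed by the hyperedges of the candidates $(X_v,i)$, for all $v\in V$ and $i\in[q]$. Each node of $H_X$ has at most $2(1+dhw)<D^4$ neighbors. So $H_X$ has rank at most $D^4$, and it has at most $N(1+dhw)\le ND^4$ nodes.

A matching of $H_X$ uses at most one hyperedge of each $v\in V$. By Lemma~\ref{lem:gadget}(i), a maximal matching uses exactly one.

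\subsection{Proving the Lower Bound}

\begin{lemma}\label{lem:algorithm}
Fix identifiers that do not depend on $X$. A deterministic algorithm with at most $t$ rounds finds a maximal matching of $H_X$ for at most a $2KN^4\,2^{-k^2}$ fraction of the inputs $X$.
\end{lemma}

\begin{proof}
Call $X$ \emph{solved} if the algorithm finds a maximal matching of $H_X$. For $v\in V$, let $o_v(X)=(X_v,i)$, where $i$ is the least index such that $v$ reports the hyperedge of $(X_v,i)$ as matched. If there is no such index, let $i=0$. If $X$ is solved and $e=\{u,v\}$ is an edge of $G$, then $(o_u(X),o_v(X))$ is an edge of $\mathcal B_e$.

Intersecting hyperedges belong to equal or adjacent nodes of $G$. So every hyperedge that contains a node within distance $t$ of $v$ in $H_X$ belongs to a node within distance $t$ of $v$ in $G$. By Lemma~\ref{lem:graph}(c), the value $o_v(X)$ does not depend on $X_z$ if $|z-v|>R$.

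Let $n_v(X,z)\in[Q]$ be the number of values $x\in[Q]$ such that replacing $X_z$ by $x$ leaves $o_v(X)$ unchanged. For each fixed $X$, the functions
\[
 f_v(z)=1-\log_Qn_v(X,z)
\]
take values in $[0,1]$. They satisfy (N1), because $o_v(X)$ contains $X_v$, and they satisfy (N2) by the previous paragraph. By Theorem~\ref{thm:nested}, they violate (N3). Let $\Lambda=Q^{k^{-4}}=2^{k^2}$. Then for every $X$ there are an edge $\{u,v\}$ and nodes $z,z'$, necessarily distinct, such that
\begin{equation}\label{eq:cross}
 n_u(X,z)<\frac{n_v(X,z)}\Lambda\qquad\text{and}\qquad n_v(X,z')<\frac{n_u(X,z')}\Lambda .
\end{equation}
There are at most $N^4$ choices for $u,v,z,z'$. It suffices to show that, for each choice, at most a $2K/\Lambda$ fraction of all inputs are solved and satisfy \eqref{eq:cross}.

Fix all entries of $X$ except $X_z$ and $X_{z'}$. The solved inputs among the remaining $Q^2$ give at most $Q^2$ edges $(o_u,o_v)$ of $\mathcal B_{\{u,v\}}$. Assign owners to them by Lemma~\ref{lem:gadget}(ii). We count the solved inputs that satisfy \eqref{eq:cross} and whose edge is owned by $o_v$.

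Fix $X_{z'}$ and a candidate $o$ of $v$. Let $S$ be the set of values of $X_z$ for which $o_v(X)=o$. For these inputs, $n_v(X,z)=|S|$. The candidate $o$ owns at most $K$ edges $(o',o)$. If a counted input has the edge $(o',o)$, then the first inequality of \eqref{eq:cross} says that fewer than $|S|/\Lambda$ values of $X_z$ give $o_u(X)=o'$. So at most $K|S|/\Lambda$ values in $S$ are counted. Summing over $o$ and $X_{z'}$ gives at most $KQ^2/\Lambda$ inputs.

The inputs whose edge is owned by $o_u$ are counted symmetrically, by fixing $X_z$ and using the second inequality of \eqref{eq:cross}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $C=9000$. By decreasing $r$ if necessary, we may assume that $\log r\le\sqrt{\log n}$. Set
\[
 k=\left\lfloor\frac{\log n}{6\log\log n}\right\rfloor,\qquad m=\left\lfloor\frac{\log r}{8000\log k}\right\rfloor .
\]
For large $n$, we have $\log k\le m\le\sqrt k$, $D^4\le r$, and $N\le n^{5/6}$. So each node of $H_X$ has fewer than $r$ neighbors, and $H_X$ has at most $n^{5/6}r\le n-r$ nodes.

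Add a component on $r$ new nodes whose hyperedges are all its nonempty subsets, and then add isolated nodes until there are $n$ nodes. Each node still has fewer than $r$ neighbors. The rank is now exactly $r$ and the maximum degree is exactly $2^{r-1}$, so these parameters reveal nothing about $X$. Lemma~\ref{lem:algorithm} applies unchanged.

Consider a randomized algorithm with at most $t$ rounds. Apply Lemma~\ref{lem:algorithm} to each outcome of its private and shared random bits. By averaging, there is an input $X$ on which it succeeds with probability at most
\[
 2KN^4\,2^{-k^2}=2^{-k^2+O(k\log k)}<1/n .
\]
Hence more than $t=\Omega(km/\log k)=\Omega(\log n\log r/(\log\log n)^3)$ rounds are necessary.
\end{proof}

\subsection{Choosing the Words}\label{sec:gadget}

\begin{proof}[Proof of Lemma~\ref{lem:gadget}]
Choose all symbols of all words independently and uniformly from $[w]$. We use the bounds $\log(Qq)\le4\beta d$, $\log Q\le\beta/8$, and $\log(Nd)=o(\beta)$.

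\emph{Property (i).} Fix $v$, $x$, and the chosen candidates, and condition on the words of these candidates. The $q$ candidates $(x,i)$ of $v$ are compatible with all of them independently, each with probability at least $(1-1/w)^{hd}\ge e^{-2\beta d}$. So all $q$ fail with probability at most $\exp(-e^{\beta d})$. There are at most $NQ(Qq)^d\le e^{5\beta d^2}$ choices. Hence (i) fails with probability $o(1)$.

\emph{The words are spread.} For an edge $e$ at $v$, call the pair $(v,e)$ \emph{spread} if the hyperedges of any $K$ distinct candidates of $v$ together contain at least $Kh/2$ nodes of $U_e$. Fix $K$ candidates and reveal their $Kh$ symbols for $e$ one at a time. Each symbol repeats an earlier symbol in the same position with conditional probability at most $K/w=1/16$. So there are at least $Kh/2$ repeats with probability at most $2^{Kh}16^{-Kh/2}=2^{-Kh}$. There are at most $Nd(Qq)^K\le e^{5\beta dK}$ choices, and $h=640\beta d$. Hence all pairs are spread with probability $1-o(1)$.

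\emph{Property (ii).} We show that no $\mathcal B_e$ has a nonempty subgraph with at most $Q^2$ edges and minimum degree at least $K$. This suffices, because we can then repeatedly remove a candidate with fewer than $K$ remaining edges and let it own them.

Let $e=\{u,v\}$, and consider subgraphs whose larger side consists of $y\le Q^2$ candidates of $u$. Condition on the words of $v$, and assume that $(v,e)$ is spread. There are at most $(Qq)^{2y}$ choices for the two sides. There are at most $y^{Ky}\le Q^{2Ky}$ ways to name $K$ neighbors for each candidate on the larger side.

Suppose that $K$ given candidates of $v$ use $b_\ell$ distinct symbols in position $\ell$. A candidate of $u$ is compatible with all of them with probability
\[
 \prod_{\ell=1}^h\Big(1-\frac{b_\ell}w\Big)\le e^{-Kh/(2w)}=e^{-K\beta/2}.
\]
These events are independent for distinct candidates of $u$. So such a subgraph exists with probability at most
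\[
 \exp\big(y\,(8\beta d+K\beta/4-K\beta/2)\big)=e^{-2\beta dy}.
\]
The sum over all $y\ge1$ and the at most $Nd$ ordered pairs $(u,v)$ is $o(1)$.
\end{proof}

\section{Open Questions}\label{sec:open}

We proved that hypergraph MM needs $\tilde\Omega(\log n\log r)$ rounds when $C(\log\log n)^2\le\log r\le\sqrt{\log n}$. The upper end of this range comes from the proof of Theorem~\ref{thm:nested}, which takes minors of order $m^2$ in a $k\times k$ matrix. If the same bound held up to $r=n$, then network decomposition would be nearly optimal for hypergraph MM. We could neither prove nor refute this.

\begin{oq}
Does hypergraph MM require $\log^{2-o(1)}n$ rounds when the rank is unrestricted?
\end{oq}

For small ranks and unrestricted degree, there is an exponential gap between our factor $\log r$ and the factor $r$ in Luby's algorithm.

\begin{oq}
Can hypergraph MM be solved in $\tilde O(\log n)\cdot\operatorname{poly}(\log r)$ rounds for every $\Delta$? Does rank $\operatorname{poly}(\log n)$ already force $\omega(\log n)$ rounds?
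\end{oq}

\end{document}
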